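\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Ot}{\widetilde{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Fast evaluation of the zeta function at large height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that evaluates the Riemann zeta function at height $t$ in the critical strip, with absolute error $\delta$, in $t^{3/10}(\log(t/\delta))^{O(1)}$ bit operations. The best previous exponent known to us is Hiary's $4/13$. For the $L$-function of a holomorphic cusp form of level one, the same approach gives the exponent $2/3$ in place of Vishe's $7/8$.
\end{abstract}

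\maketitle

\section{Introduction}
This paper concerns the cost of computing a single value $\zeta(\sigma+it)$ of the Riemann zeta function when the height $t$ is large. Given a tolerance $\delta$, the task is to return a number that is provably within $\delta$ of this value. Such computations are used to locate zeros and to test conjectures on the size of $\zeta$ \cite{BH}.

The Riemann--Siegel formula reduces the task to a sum of about $\sqrt{t/2\pi}$ terms, and the question is how far the exponent $1/2$ can be lowered. To the best of our knowledge, the smallest exponent proved so far is $4/13$, obtained by Hiary in 2011 \cite{H2}. We lower it to $3/10$.

\subsection{Directly related works}
Sch\"onhage \cite{Sch} reached the exponent $3/8$ with a table computed by the fast Fourier transform (FFT). Heath-Brown reached $1/3$; see the account in \cite{H2}. Hiary gave a second method with exponent $1/3$, based on his algorithm for quadratic exponential sums \cite{H1}. The algorithm of Odlyzko and Sch\"onhage \cite{OS} amortizes the work over many nearby heights, but it does not speed up a single evaluation.

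The closest work is Hiary's third method \cite{H2}. In our notation, it cuts the main sum into about $t^{1/3}/\ell$ cubic exponential sums and reads each of them from an FFT table of size $\ell^{12}$. Balancing the two costs gives $4/13$. We keep this overall design and show that tables of size $\ell^9$ suffice.

The reduction comes from an idea of Bombieri and Iwaniec \cite{BI}. They center each block at a point where the second derivative of the phase is rational and apply Poisson summation, which leaves a short sum depending on four parameters. They then bound these sums on average, whereas we evaluate them. The exponent $3/10$ is twice the exponent $3/20$ that marks the limit of their method for bounding $\zeta$; see \cite{Hux}. Jutila \cite{Jut} developed a similar rational dissection for modular forms.

Vishe \cite{Vi} computed $L$-functions of cusp forms with exponent $7/8$. He wrote the value as an integral along a long orbit and grouped together segments that stay close to each other. We adopt this view of $L$-values as orbit integrals. For $\zeta$ we obtain the integral from Tate's formula \cite{Ta} with a suitable Gaussian test function.

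\subsection{Connection to work on ball harmonics}
Kileel, Marshall, Mickelin and Singer \cite{KMMS} compute many oscillatory integrals at once, one for each Dirichlet eigenfunction of the ball. A plane-wave expansion expresses each integral as an angular transform of Fourier data at some radius. They carry out that transform only at Chebyshev radii, and then interpolate to the scattered radii that are needed. Algorithm 1 below has the same three steps, and its node count follows their Lemma 4.1. Three further points arise for $\zeta$.
\begin{itemize}
\item First, the integrals must be transforms of one common function. We arrange this through the scaling symmetry of $x^{it}$.
\item Second, the parameters come from continued fractions and can be very unbalanced. The node count must be uniform in them.
\item Third, the endpoints of an integral are extra parameters that we cannot afford to tabulate finely. We remove them by a recursion of depth $O(\log\log t)$.
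\end{itemize}

\subsection{Conventions}
We write $e(x)=e^{2\pi i x}$ and $\widehat g(p)=\int g(x)e(-px)\dd x$. Appendix~\ref{app:conv} collects the standard facts that we use on Gaussian integrals, interpolation, Gauss sums and rounding.

\section{Main result}

\subsection{Setup}\label{sec:setup}
Let $t\ge3$, $1/2\le\sigma\le1$ and $0<\delta<1$, and put $\Lambda=\lceil\log_2(t/\delta)\rceil$. The inputs are dyadic rationals with $O(\Lambda)$ bits. We count bit operations on a random-access machine, and $\Ot(\cdot)$ hides a fixed power of $\Lambda$.

Euler--Maclaurin summation computes $\zeta$ in $(t+\Lambda)^{O(1)}$ operations. We may therefore assume that $t$ exceeds a large constant and that $\Lambda\le t^{1/100}$. A quantity is \emph{negligible} if it is $\exp(-\Omega(\Lambda^2))$, and $A\approx B$ means that $A-B$ is negligible. A negligible quantity remains so after multiplication by $t^{O(1)}$, and it is smaller than $\delta$. Set
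$$
T=t/2\pi,\qquad \varepsilon=T^{-1/3},\qquad w=\sigma-it .
$$
We compute $\zeta(w)$, which is the complex conjugate of $\zeta(\sigma+it)$.

\subsection{Arc integrals}
Define
$$
g(y)=e\Big(T(y-1)-\tfrac12T(y-1)^2\Big)\,e^{-\pi(y-1)^2/\varepsilon^2},
\qquad S(c)=\sum_{n\in\mathbb Z}g(n/c).
$$
The phase of $g$ is the quadratic Taylor polynomial of $T\log y$ at $y=1$. For real $u_0,u_1$, the oriented integral
$$
I(u_0,u_1)=\int_{u_0}^{u_1}S(e^{\varepsilon u})\,e^{-\varepsilon uw}\dd u
$$
is called an \emph{arc integral} of length $|u_1-u_0|$.

\subsection{Main analytic result}
\begin{theorem*}[Informal Statement]
Up to an easily computed factor, $\zeta(w)$ is an arc integral of length $\Ot(t^{1/3})$. After $\Ot(L^9)$ operations of precomputation, every arc integral of length at most $L$ costs $\Ot(1)$ operations. The choice $L=T^{1/30}$ gives a total of $\Ot(t^{3/10})$.
\end{theorem*}
The precise statement is Theorem~\ref{thm:main}.

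\section{Algorithms}
We begin with the guarantees, and then derive the identities on which the algorithms rest.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that computes $\zeta(\sigma+it)$ with error at most $\delta$ in $\Ot(t^{3/10})$ bit operations, including all precomputation. More generally, for $1\le L\le T^{1/30}$ it can be run with $\Ot(t^{1/3}/L)$ operations and $\Ot(L^9)$ bits of memory.
\end{theorem}

\begin{theorem}\label{thm:mod}
Fix a holomorphic cusp form $f(z)=\sum_{n\ge1}a_ne(nz)$ of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$, such that $a_n$ can be computed to $B$ bits in $(nB)^{O(1)}$ operations. Let $L(f,s)$ be the continuation of $\sum a_nn^{-s}$. Then $L(f,k/2+it)$ can be computed with error at most $\delta$ in $\Ot(t^{2/3})\,2^{O(\sqrt{\log t})}$ bit operations.
\end{theorem}

The proofs are in Appendices~\ref{app:main} and~\ref{app:mod}.

\begin{remark}[Scope]
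The functional equation extends Theorem~\ref{thm:main} to the left half of the critical strip. Both results are asymptotic. We have not optimized the powers of $\Lambda$, implemented the algorithms, or proved any lower bound.
\end{remark}

\subsection{Key analytic identities}
For $x>-1/\varepsilon$ let
$$
G(x)=T\big(\log(1+\varepsilon x)-\varepsilon x+\tfrac12\varepsilon^2x^2\big)=\tfrac13x^3-\tfrac14\varepsilon x^4+\cdots,
$$
so that $G'(x)=x^2/(1+\varepsilon x)$. The first identity reduces $\zeta$ to one long arc.

\begin{lemma}\label{lem:tate}
Let $Z=\int_0^\infty(g(y)+g(-y))y^{w-1}\dd y$, and define $u_\pm$ by $e^{\varepsilon u_-}=1/2$ and $e^{\varepsilon u_+}=2T$. Then
$$
Z\,\zeta(w)\approx\varepsilon\, I(u_-,u_+).
$$
Moreover $|Z|\ge\varepsilon/2$, and $Z$ can be computed with negligible error in $\Ot(1)$ operations.
\end{lemma}

\begin{proof}
Keep $g$ fixed and let $w$ vary. For $\operatorname{Re}w>1$, termwise integration gives $Z\zeta(w)=\int_0^\infty(S(c)-g(0))c^{-w-1}\dd c$. Hence
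\begin{align*}
Z\zeta(w)={}&\int_{1/2}^{2T}S(c)\frac{\dd c}{c^{w+1}}
+\int_0^{1/2}(S(c)-g(0))\frac{\dd c}{c^{w+1}}\\
&+\int_{2T}^\infty(S(c)-c\,\widehat g(0))\frac{\dd c}{c^{w+1}}
-\frac{2^wg(0)}{w}+\frac{(2T)^{1-w}\,\widehat g(0)}{w-1}.
\end{align*}
Poisson summation gives $S(c)=c\sum_m\widehat g(mc)$, so the identity continues to $\operatorname{Re}w>0$, $w\ne1$. Since $g(1+x)=e(Tx)\exp(-\pi(\varepsilon^{-2}+iT)x^2)$, formula \eqref{eq:gauss} yields
$$
|g(y)|=e^{-\pi(y-1)^2/\varepsilon^2},\qquad
|\widehat g(p)|\le e^{-\pi(p/T-1)^2/(2\varepsilon^2)} .
$$
As $\varepsilon^{-1}\ge\Lambda$, the last four terms are negligible. The first term is $\varepsilon I(u_-,u_+)$.

The substitution $y=1+\varepsilon x$ gives
$$
Z\approx\varepsilon\int_{-\Lambda}^{\Lambda}e(-G(x))(1+\varepsilon x)^{\sigma-1}e^{-\pi x^2}\dd x ,
$$
which the quadrature of \S\ref{sec:cheb} computes in $\Ot(1)$ operations. As $t\to\infty$ the integral tends to $\int\cos(2\pi x^3/3)e^{-\pi x^2}\dd x$. By $\cos z\ge1-z^2/2$, this limit is at least $1-5/(12\pi)>1/2$.
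\end{proof}

Next we define the common function. For real $v$ put
$$
r_v=e^{\varepsilon v},\qquad x_v=(r_v-1)/\varepsilon,\qquad p_v=G'(x_v),\qquad A_v=r_v^{-2}-iG''(x_v),
$$
and
\begin{equation}\label{eq:packet}
\varphi_v(x)=r_v^{-\sigma}\,e\big(G(x_v)+p_v(x-x_v)\big)\,e^{-\pi A_v(x-x_v)^2},
\qquad \Psi_v=\int_0^v\varphi_{v'}\dd v'.
\end{equation}
For real $y,\beta,\kappa$ and $\rho>0$, define
\begin{equation}\label{eq:F}
F_v(y,\beta,\kappa,\rho)=\sum_{p\in\kappa+\rho\mathbb Z}e(\beta p^2+yp)\,\widehat\Psi_v(p).
\end{equation}
The following plane-wave expansion is the basis of the algorithm. It shows that an arc starting at a suitable point depends on that point only through four parameters and a scalar factor.

\begin{theorem}\label{thm:identity}
Let $a,q$ be coprime positive integers, and let $\bar a$ be an integer with $a\bar a\equiv1\pmod q$. Define $c_*=e^{\varepsilon u_*}=\sqrt{Tq/a}$ and
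$$
h=\varepsilon c_*,\qquad \rho=h/q,\qquad\beta=\bar aq/(2h^2).
$$
There are $\mu,y,\kappa$ with $|\mu|\le hc_*^{-\sigma}$, $|y|\le1/(2\rho)$ and $|\kappa|\le\rho/2$ such that
$$
I(u_*,u_*+v)=\mu\,F_v(y,\beta,\kappa,\rho)\qquad\text{for all real }v .
$$
If $a,q,|\bar a|\le t^{O(1)}$, these numbers can be computed in $\Ot(1)$ operations.
\end{theorem}

\begin{proof}
Write $n=c_*+hx$ and $c=c_*r_v$, so that $n/c-1=\varepsilon(x-x_v)/r_v$. The phase of $g(n/c)r_v^{it}$ is the quadratic Taylor polynomial of $T\log(1+\varepsilon x)$ at $x_v$. We have $T\log(1+\varepsilon x)=Q(x)+G(x)$, where $Q(x)=T(\varepsilon x-\varepsilon^2x^2/2)$ is quadratic. Therefore
$$
g(n/c)\,c^{-w}=c_*^{-w}\,e(Q(x))\,\varphi_v(x).
$$
Because $T/c_*^2=a/q$, we also have $Q(x)=-an^2/(2q)+2Tn/c_*-3T/2$. Put
$$
\chi(n)=e\Big(-\frac{an(n-q)}{2q}\Big),\qquad \xi=\frac{2T}{c_*}-\frac a2 .
$$
Summing over $n$ and integrating in $v$ gives
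\begin{equation}\label{eq:local}
I(u_*,u_*+v)=c_*^{-w}e(-3T/2)\sum_{n\in\mathbb Z}\chi(n)\,e(\xi n)\,\Psi_v\Big(\frac{n-c_*}{h}\Big).
\end{equation}

The sequence $\chi$ has period $q$. Let $\gamma(m)=q^{-1}\sum_{n\bmod q}\chi(n)e(-mn/q)$. The relation $\chi(n+r)=\chi(n)\chi(r)e(-arn/q)$ implies
$$
\gamma(m)=\chi(r)\,e(-mr/q)\,\gamma(m+ar).
$$
Take $r=-m\bar a$, write $a\bar a=1+jq$, and use $m^2\equiv m\pmod2$. This gives
$$
\gamma(m)=\gamma(0)\,e\Big(\frac{\bar am^2}{2q}+\frac{(a+j)\bar am}{2}\Big).
$$
In particular $\gamma$ is even. By Poisson summation, the sum in \eqref{eq:local} equals
$$
h\sum_{m\in\mathbb Z}\gamma(m)\,e\big(-(m/q-\xi)c_*\big)\,\widehat\Psi_v\big(\rho(m-q\xi)\big).
$$
The points $p=\rho(m-q\xi)$ form a coset $\kappa+\rho\mathbb Z$ with $|\kappa|\le\rho/2$. The phase is a real quadratic polynomial in $p$ with leading coefficient $\bar a/(2q\rho^2)=\beta$. Changing its linear coefficient $y$ by a multiple of $1/\rho$ multiplies all terms by the same unimodular number, so we may take $|y|\le1/(2\rho)$. The remaining constants form $\mu$. All of them are explicit except $\gamma(0)$, which has modulus at most one and is computed as in \S\ref{sec:gs}.
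\end{proof}

\subsection{Choice of anchor}
We call the point $u_*$ of Theorem~\ref{thm:identity} an \emph{anchor}. Every arc has a nearby anchor with small $\beta$.

\begin{lemma}\label{lem:anchor}
Let $1\le\ell\le T^{1/30}$ and $1/4\le e^{\varepsilon u_0}\le4T$. In $\Ot(1)$ operations one can find $a,q,\bar a$ of size $t^{O(1)}$ such that
$$
|u_*-u_0|\le\ell,\qquad|\beta|\le2/\ell .
$$
In particular $|\mu|$, $\rho$ and $1/\rho$ are at most $t^{O(1)}$.
\end{lemma}

\begin{proof}
Put $c_0=e^{\varepsilon u_0}$, $\alpha=T/c_0^2$ and $\eta=\ell\varepsilon\alpha=\ell/(\varepsilon c_0)^2$. Choose a rational $\alpha'$ with $O(\Lambda)$ bits and $|\alpha'-\alpha|\le\eta/2$. Let $a_i/q_i$ be its continued fraction convergents, with $q_{-1}=0$ and $q_0=1$.

Take the largest $i\ge0$ with $q_{i-1}q_i\le2/\eta$, and set $a/q=a_i/q_i$ and $\bar a=(-1)^{i-1}q_{i-1}$. Then $a\bar a\equiv1\pmod q$ and $q\le\max(1,2/\eta)$. Either $a/q=\alpha'$, or $|a/q-\alpha'|\le1/(q_iq_{i+1})<\eta/2$. Thus $a/(q\alpha)=(c_0/c_*)^2$ is within $\ell\varepsilon=o(1)$ of $1$. This gives $a>0$ and $|u_*-u_0|\le\ell$. Finally,
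$$
|\beta|\le\frac1{\eta h^2}=\frac{(c_0/c_*)^2}{\ell}\le\frac2\ell .\qedhere
$$
\end{proof}

\subsection{Fast algorithms}\label{sec:alg}
Fix a scale $1\le\ell\le T^{1/30}$ and a number $|v|\le3\ell$. Put
$$
X=\Lambda\ell,\qquad P=\Lambda\ell^2,\qquad\psi(p)=\int_{-X}^X\Psi_v(x)e(-px)\dd x .
$$
We will see that only the range $1/(2X)\le\rho\le2P$ matters. Cover it by $O(\Lambda)$ intervals $[R,2R]$ with $1/(2X)\le R\le2P$. For each $R$, let $M=\lceil P/R\rceil$ and
\begin{equation}\label{eq:H}
H(\theta,b,\kappa,\rho)=\sum_{|m|\le M}e(\theta m+bm^2)\,\psi(\kappa+\rho m),
\end{equation}
considered on the box
$$
0\le\theta\le1,\qquad|b|\le8R^2/\ell,\qquad|\kappa|\le R,\qquad R\le\rho\le2R .
$$
Let $N$ be the least power of two exceeding $2M$. Cut the box into as few equal cells as possible, with side $1/N$ in $\theta$ and sides at most $1/M^2$, $1/X$, $1/(MX)$ in $b,\kappa,\rho$. Each cell carries a tensor grid with $\Lambda^2$ Chebyshev nodes per variable.

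\medskip\noindent\textbf{Algorithm 1} (table for $F_v$ at scale $\ell$).
\begin{enumerate}
\item For every $R$ and every node $(\kappa,\rho)$, compute the Fourier data $\psi(\kappa+\rho m)$ for $|m|\le M$.
\item For every $R$ and every node $(b,\kappa,\rho)$, compute $H$ at all nodes $\theta$ by the FFT.
\item To answer a query $(y,\beta,\kappa,\rho)$, bring $\rho$ into range by Lemma~\ref{lem:range}. Interpolate $H$ at $\theta=(y+2\beta\kappa)\rho\bmod1$ and $b=\beta\rho^2$, and multiply by $e(\beta\kappa^2+y\kappa)$.
\end{enumerate}

\medskip
The endpoints of an arc are generally not tabulated. We round them, and pass the two short arcs that are left over to a smaller scale. Put
$$
\ell_0=L,\qquad \ell_{j+1}=\max\big(1,\ell_j^2/(2L)\big),
$$
and let $J$ be the first index with $\ell_J=1$.

\medskip\noindent\textbf{Algorithm 2} (evaluation of $\zeta(w)$).
\begin{enumerate}
\item For each $j<J$, build the tables at scale $\ell_j$ for all $v\in\ell_{j+1}\mathbb Z$ with $|v|\le3\ell_j$.
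\item Cut $[u_-,u_+]$ into $\lceil(u_+-u_-)/L\rceil$ equal arcs, and assign them level $0$.
\item For an arc $I(u_0,u_1)$ of level $j<J$, find an anchor $u_*$ for $u_0$ at scale $\ell_j$. Let $v_0,v_1$ be the multiples of $\ell_{j+1}$ nearest to $u_0-u_*$ and $u_1-u_*$. Then
\begin{equation}\label{eq:split}
I(u_0,u_1)=\mu\,(F_{v_1}-F_{v_0})+I(u_0,u_*+v_0)+I(u_*+v_1,u_1).
\end{equation}
Read the first term from the tables, and evaluate the other two at level $j+1$.
\item For an arc of level $J$, find an anchor at scale $1$. Run Algorithm 1 afresh for $v_0=u_0-u_*$ and $v_1=u_1-u_*$, and return $\mu(F_{v_1}-F_{v_0})$.
\item Add the values of the level $0$ arcs and multiply by $\varepsilon/Z$.
\end{enumerate}

\section{Key discrete results}
The exponent is determined by the number of nodes in Algorithm 1. Throughout this section, $\ell,v,X,P$ are as in \S\ref{sec:alg}, and a query is \emph{admissible} if
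$$
|\beta|\le2/\ell,\qquad|y|\le1/(2\rho),\qquad|\kappa|\le\rho/2,\qquad\rho^{\pm1}\le t^{O(1)} .
$$

\subsection{Range of the radial variable}
Let $\Psi_{v,\beta}$ be the function with Fourier transform $e(\beta p^2)\widehat\Psi_v(p)$.

\begin{lemma}\label{lem:decay}
We have $\|\Psi_v\|_{L^1}=O(\ell)$. If $|\beta|\le2/\ell$, $|p|\ge P$ and $|x|\ge X$, then
$$
|\widehat\Psi_v(p)|\le O(\ell)\,e^{-\Omega(p^2/\ell^2)},\qquad
|\Psi_{v,\beta}(x)|\le O(\ell^2)\,e^{-\Omega(x^2)} .
$$
\end{lemma}

\begin{proof}
It suffices to bound $\varphi_v$ for $|v|\le3\ell$ and then integrate in $v$. Since $\varepsilon\ell=o(1)$, we have $r_v\asymp1$, $x_v=O(\ell)$, $p_v=O(\ell^2)$, $\operatorname{Re}A_v\asymp1$ and $A_v=O(\ell)$. The $L^1$ bound follows at once. By \eqref{eq:gauss},
$$
\widehat\varphi_v(p)=r_v^{-\sigma}A_v^{-1/2}\,e(G(x_v)-px_v)\,e^{-\pi(p-p_v)^2/A_v}.
$$
Here $\operatorname{Re}(1/A_v)=\Omega(\ell^{-2})$, and $|p-p_v|\ge|p|/2$ when $|p|\ge P$. This gives the first decay bound.

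Put $B=1/A_v-2i\beta$. By \eqref{eq:gauss} again, the inverse transform of $e(\beta p^2)\widehat\varphi_v(p)$ has modulus
$$
r_v^{-\sigma}|A_vB|^{-1/2}\exp\big(-\pi(x-x_v+2\beta p_v)^2\operatorname{Re}(1/B)\big).
$$
We have $|B|\ge\operatorname{Re}(1/A_v)=\Omega(\ell^{-2})$, so the prefactor is $O(\ell)$. Since $\beta A_v=O(1)$,
$$
\operatorname{Re}(1/B)=\frac{\operatorname{Re}A_v}{|1-2i\beta A_v|^2}=\Omega(1).
$$
Finally $x_v-2\beta p_v=O(\ell)$, and the second decay bound follows.
\end{proof}

\begin{lemma}\label{lem:range}
In $\Ot(1)$ operations, an admissible query can be either recognized as negligible or reduced to an admissible query with $1/(2X)\le\rho\le2P$. The reduction introduces a known factor of size $t^{O(1)}$ and a negligible error.
\end{lemma}

\begin{proof}
Suppose that $\rho\ge2P$. For $m\ne0$ we have $|\kappa+\rho m|\ge(2|m|-1)P$, so Lemma~\ref{lem:decay} gives
$$
F_v\approx e(\beta\kappa^2+y\kappa)\,\widehat\Psi_v(\kappa).
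$$
The right side does not involve $\rho$. It is negligible if $|\kappa|>P$. Otherwise we may replace $\rho$ by $2P$, and the query stays admissible.

Suppose that $\rho\le1/(2X)$. Poisson summation and Lemma~\ref{lem:decay} give
$$
\rho F_v=\sum_{j\in\mathbb Z}e(j\kappa/\rho)\,\Psi_{v,\beta}(y-j/\rho)\approx\Psi_{v,\beta}(y),
$$
because $|y-j/\rho|\ge(2|j|-1)X$ for $j\neq0$. This is negligible if $|y|>X$. Otherwise we may replace $\rho$ by $1/(2X)$ and multiply the result by $1/(2X\rho)$. The query again stays admissible.
\end{proof}

\subsection{Number of nodes}

\begin{lemma}\label{lem:table}
Steps 1 and 2 of Algorithm 1 take $\Ot(\ell^9)$ operations. Step 3 then answers any admissible query with negligible error in $\Ot(1)$ operations.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:range} we may assume that $R\le\rho\le2R$ for one of the chosen values $R$. Note that $M\le3P/R$ and $RX\ge1/2$.

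\emph{Accuracy.} If $|m|>M$, then $|\kappa+\rho m|\ge P$. By Lemma~\ref{lem:decay} these terms of \eqref{eq:F} may be dropped, and $\widehat\Psi_v$ may be replaced by $\psi$. Hence $F_v\approx e(\beta\kappa^2+y\kappa)H(\theta,b,\kappa,\rho)$, with $\theta$ and $b$ as in Step 3. This point lies in the box. Now
$$
H=\sum_{|m|\le M}\int_{-X}^X\Psi_v(x)\,e(\theta m+bm^2-\kappa x-\rho mx)\dd x
$$
is a superposition of exponentials with total mass $O(M\ell)$. Their frequencies in $\theta,b,\kappa,\rho$ are at most $M$, $M^2$, $X$, $MX$. Each side of a cell is at most the reciprocal of the corresponding frequency. By \S\ref{sec:cheb}, the interpolation error is negligible.

\emph{Node count.} The numbers of cells along the four axes are
$$
\theta:\ O(M),\qquad b:\ O(P^2/\ell),\qquad\kappa:\ O(RX),\qquad\rho:\ O(PX).
$$
The first and third counts depend on $R$, but their product is $O(PX)$. The number of cells is therefore
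$$
O\big((PX)^2P^2/\ell\big)=\Ot(\ell^9)
$$
for every $R$. Each cell has $\Lambda^8$ nodes, so a query costs $\Ot(1)$.

\emph{Cost of Step 1.} All arguments of $\psi$ lie in $[-8P,8P]$, and $\psi$ has frequencies at most $X$. We tabulate it on $O(PX)=\Ot(\ell^3)$ Chebyshev cells, after which each value costs $\Ot(1)$.

A tabulated value is the integral of $\varphi_{v'}(x)e(-px)$ over a rectangle in $(v',x)$ with sides $\Ot(\ell)$. By \eqref{eq:packet}, the integrand is the exponential of a function that is holomorphic and $\Ot(\ell^3)$ on the polydisc $|v'|\le4\ell$, $|x|\le2X$. By Cauchy's estimate, the gradient of that function is $\Ot(\ell^2)$ near the rectangle. The integrand is $O(1)$ on the rectangle, hence also within complex distance $1/\Ot(\ell^2)$ of it. Quadrature on $\Ot(\ell^6)$ squares therefore has negligible error, and the table for $\psi$ costs $\Ot(\ell^9)$. Step 1 then needs $\Ot(RX\cdot PX\cdot M)=\Ot(\ell^6)$ values of $\psi$.

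\emph{Cost of Step 2.} The nodes in $\theta$ form $\Lambda^2$ translates of the grid $\{0,1/N,\dots,(N-1)/N\}$. For fixed $(b,\kappa,\rho)$, the values \eqref{eq:H} on one translate are given by one FFT of length $N$. The cost is thus $\Ot(1)$ per node.
\end{proof}

\section{Conclusion}
We lowered the exponent for one evaluation of $\zeta$ from $4/13$ to $3/10$, and the exponent for holomorphic cusp forms of level one from $7/8$ to $2/3$. In both cases, anchoring an arc at a rational point removes one parameter, and interpolation shares the remaining work among all arcs.

At the optimal scale for $\zeta$, the number of arcs is comparable to the number of cells. A smaller exponent therefore seems to require a way to sum many arcs without visiting each one. Whether $t^{o(1)}$ operations suffice remains open.

\appendix

\section{Proof of Theorem \ref{thm:main}}\label{app:main}
We treat accuracy and cost in two claims. The definition of the scales gives $2L/\ell_j=2^{2^j}$ for $j<J$. Since $\ell_{J-1}>1$ when $J\ge1$, it follows that
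\begin{equation}\label{eq:depth}
2^J\le2\log_2(2L)=O(\Lambda).
\end{equation}

\subsection{Accuracy of Algorithm 2}
\begin{claim}
The output of Algorithm 2 differs from $\zeta(w)$ by a negligible amount.
\end{claim}

\begin{proof}
By induction, an arc of level $j$ has length at most $\ell_j$. Its endpoints are within $\sum_i\ell_i=O(L)$ of $[u_-,u_+]$. Since $\varepsilon L=o(1)$, Lemma~\ref{lem:anchor} applies to it.

That lemma gives $|u_0-u_*|\le\ell_j$ and $|u_1-u_*|\le2\ell_j$. Hence $|v_0|,|v_1|\le3\ell_j$, so the required tables exist and the queries are admissible. Equation \eqref{eq:split} is exact by Theorem~\ref{thm:identity}, as is the formula in Step 4.

Each table value has negligible error by Lemma~\ref{lem:table}, and it is multiplied by a factor $\mu$ of size $t^{O(1)}$. There are $t^{O(1)}$ such terms. The claim now follows from Lemma~\ref{lem:tate} and \S\ref{sec:round}.
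\end{proof}

\subsection{Computational complexity of Algorithm 2}
\begin{claim}
Algorithm 2 uses $\Ot(L^9+t^{1/3}/L)$ operations and $\Ot(L^9)$ bits of memory.
\end{claim}

\begin{proof}
Level $j<J$ needs $O(\ell_j/\ell_{j+1})=O(L/\ell_j)$ tables. By Lemma~\ref{lem:table}, they cost $\Ot(L\ell_j^8)\le\Ot(L^9)$ in total.

We have $u_+-u_-=\varepsilon^{-1}\log(4T)$, so there are $\Ot(t^{1/3}/L)$ arcs of level $0$. By \eqref{eq:depth}, each gives rise to $O(\Lambda)$ arcs over all levels. An arc of level $j<J$ needs one anchor and two queries. An arc of level $J$ needs in addition two tables at scale $1$. In both cases the cost is $\Ot(1)$. The arcs can be processed one at a time, so the tables dominate the memory.
\end{proof}

For $L\le T^{1/30}$ we have $L^9=O(t^{1/3}/L)$. The choice $L=T^{1/30}$ gives $\Ot(t^{3/10})$, which completes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:mod}}\label{app:mod}
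In this appendix $\varepsilon=1/t$ and $w=k/2-it$, and the letters $g$, $A$, $I$ and $J$ are redefined. Conjugating the coefficients of $f$ changes the sign of $t$, so it suffices to compute $L(f,w)$. Constants may depend on $f$.

\subsection{The orbit integral}
For $g\in\mathrm{SL}_2(\mathbb R)$ put $\Theta(g)=(g_{21}i+g_{22})^{-k}f(g\cdot i)$. This function is bounded and left invariant under $\mathrm{SL}_2(\mathbb Z)$. It is $O(e^{-y})$ when $y=\operatorname{Im}(g\cdot i)\ge1$. If $\log\|g\|=\Lambda^{O(1)}$, it can be evaluated in $\Ot(1)$ operations by reducing $g\cdot i$ to the fundamental domain and summing the Fourier series. Define
$$
A(v)=\begin{pmatrix}e^{\varepsilon v/2}&\frac2\varepsilon\sinh\frac{\varepsilon v}2\\0&e^{-\varepsilon v/2}\end{pmatrix},\qquad
I(g,v)=\int_0^v\Theta(gA(v'))\,e^{-iv'}\dd v' .
$$
The matrices $A(v)$ form a one-parameter group, so
\begin{equation}\label{eq:cocycle}
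I(g,u+v)=I(g,u)+e^{-iu}I(gA(u),v).
\end{equation}
The integrand is holomorphic and bounded in a fixed strip about the real axis. Quadrature therefore computes $I(g,v)$ in $\Ot(1+|v|)$ operations.

Let $g_0$ be the upper triangular matrix with positive diagonal that acts by $z\mapsto1+\varepsilon z$. Then $g_0A(v)\cdot i=e^{\varepsilon v}(1+i\varepsilon)$. The Mellin transform of $f$ along this ray gives
$$
(2\pi(\varepsilon-i))^{-w}\,\Gamma(w)\,L(f,w)=\varepsilon^{1-k/2}\int_{-\infty}^\infty\Theta(g_0A(v))\,e^{-iv}\dd v .
$$
By Stirling's formula, the factor multiplying $L(f,w)$ has modulus $\asymp t^{(k-1)/2}$. The range $|v|>t\log(t\Lambda^2)$ is negligible, because there either $z=g_0A(v)\cdot i$ or $-1/z$ has imaginary part at least $\Lambda^2/2$. For bounded $t$ we integrate directly, after increasing $\Lambda$ by a constant. From now on $t$ is large.

\subsection{Anchors and nodes}
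For $b\in\mathbb R$ and $\rho>0$ let
$$
g_{b,\rho}=\begin{pmatrix}b\rho^{-1/2}&-\rho^{1/2}\\ \rho^{-1/2}&0\end{pmatrix},
$$
which acts by $z\mapsto b-\rho/z$.

\begin{claim}\label{cl:anchor}
Let $1\le\ell\le t^{1/3}$ and $\log\|g\|=\Lambda^{O(1)}$. In $\Ot(1)$ operations one can find $\gamma\in\mathrm{SL}_2(\mathbb Z)$ and $|u|\le3\ell$ such that $\gamma gA(u)=g_{b,\rho}$, where $b=O(\rho/\ell)$ and $\rho^{\pm1/2}=O(\ell\|g\|)$.
\end{claim}

\begin{proof}
Apply Gauss reduction to the lattice spanned by the rows of $g$, in the norm $(\ell x^2+y^2/\ell)^{1/2}$. The two basis vectors make an angle between $60^\circ$ and $120^\circ$, and the product of their norms is $O(1)$. One of them, say $(x,y)$, thus makes an angle of at least $30^\circ$ with the second axis. It satisfies $|y|\le2\ell|x|$, and its norm is $\asymp\sqrt\ell\,|x|$.

Choose $\gamma$ so that $\gamma g$ has this vector as its bottom row, with $x>0$, and the other vector $(x',y')$ as its top row, up to sign. For $u=\varepsilon^{-1}\log(1-\varepsilon y/x)$ we have $|u|\le3\ell$, and the lower right entry of $\gamma gA(u)$ vanishes. Then $\rho^{-1/2}\asymp x$ and $|b|/\rho\asymp|xx'|=O(1/\ell)$.

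Every nonzero lattice vector has norm at least $1/(\sqrt\ell\,\|g\|)$, so both basis vectors have norm $O(\sqrt\ell\,\|g\|)$. This gives the bounds on $\rho$.
\end{proof}

\begin{claim}\label{cl:nodes}
Let $|v|\le5\ell$. On a region $R\le\rho\le2R$, $b=O(R/\ell)$, the function $I(g_{b,\rho},v)$ can be interpolated with negligible error from $\Ot(\ell^2)$ nodes.
\end{claim}

\begin{proof}
For $|v'|\le5\ell$, the point $z=A(v')\cdot i$ satisfies $\operatorname{Im}z\asymp1$ and $|z|=O(\ell)$. We have
$$
\Theta(g_{b,\rho}A(v'))=e^{k\varepsilon v'/2}\rho^{k/2}z^{-k}f(b-\rho/z).
$$
The argument of $f$ has imaginary part $y_0\asymp\rho/|z|^2$. Change $b$ and $\rho$ by complex amounts of size at most $c\rho/\ell^2$ and $c\rho/\ell$, where $c$ is a small constant. The argument then moves by at most $y_0/2$. Since $f=O(y_0^{-k/2})$ there, the expression remains holomorphic and $O(1)$. By \S\ref{sec:cheb}, $O(\ell)$ cells along each axis suffice.
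\end{proof}

\subsection{The algorithm and its cost}
Let $K=2^{\lceil\sqrt{\log_2t}\,\rceil}$ and $\ell_j=K^j$. Let $J\le\sqrt{\log_2t}$ be the largest index with $\ell_J\le t^{1/3}$. The procedure of level $j$ evaluates $I(g,v)$ for $|v|\le\ell_j$. Level $0$ is quadrature.

For $j\ge1$, we store the values $I(g_{b,\rho},m\ell_{j-1})$, $|m|\le5K$, at the nodes of Claim~\ref{cl:nodes} for $\ell=\ell_j$. By \eqref{eq:cocycle}, each node needs $O(K)$ calls to level $j-1$. To evaluate $I(g,v)$, apply Claim~\ref{cl:anchor} and write
$$
I(g,v)=e^{-iu}\big(I(g_{b,\rho},v-u)-I(g_{b,\rho},-u)\big).
$$
Round $v-u$ and $-u$ to multiples of $\ell_{j-1}$. By \eqref{eq:cocycle}, this leaves two interpolations and two calls to level $j-1$. A call to level $j$ therefore costs $\Ot(2^j)$.

The matrices passed to level $J$ have $\log\|g\|=O(\Lambda)$. Those passed from level $j$ to level $j-1$, by a query or by a node, have norm $O(\ell_j\max(\rho^{1/2},\rho^{-1/2}))$. By Claim~\ref{cl:anchor}, the required range of $\log\rho$ grows by $O(\log t)$ per level. So $O(\Lambda^{3/2})$ dyadic values of $R$ suffice at every level.

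Each level multiplies the error by at most $K\Lambda^{O(1)}$. The total amplification is $\exp(O(\Lambda\log\Lambda))$, so the error stays negligible. The whole integral needs $\Ot(t/\ell_J)$ calls to level $J$, and $t^{1/3}/K<\ell_J\le t^{1/3}$. The total cost is
$$
\Ot\big(2^JK\ell_J^2+2^Jt/\ell_J\big)=\Ot(t^{2/3})\,2^{O(\sqrt{\log t})},
$$
as claimed. \qed

\section{Conventions}\label{app:conv}

\subsection{Gaussian integrals}
For $\operatorname{Re}A>0$,
\begin{equation}\label{eq:gauss}
\int_{\mathbb R}e^{-\pi Ax^2}e(-px)\dd x=A^{-1/2}e^{-\pi p^2/A}.
\end{equation}

\subsection{Chebyshev interpolation}\label{sec:cheb}
Interpolating a complex-valued function $h$ at $n$ Chebyshev nodes on an interval of length $d$ gives error at most $4(d/4)^n\sup|h^{(n)}|/n!$. The interpolation operator has norm $O(\log n)$ in the supremum norm; see \cite{Tr}. We always take $n=\Lambda^2$. The error is then negligible in two cases:
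\begin{enumerate}
\item $h$ is a superposition, of total mass $t^{O(1)}$, of functions $e(\nu x)$ with $|\nu|d\le1$;
\item $h$ is holomorphic and bounded by $t^{O(1)}$ within distance $d$ of the interval.
\end{enumerate}
Applying this to one variable at a time gives the same conclusion for tensor grids in at most four variables. By quadrature we mean integration of the interpolant on each cell.

\subsection{Gauss sums}\label{sec:gs}
For integers $a,b,q$ with $q\neq0$ and $aq+b$ even, let $\mathcal G(a,b,q)=\sum_{n=0}^{|q|-1}e\big((an^2+bn)/(2q)\big)$. For $a\ne0$, the reciprocity law \cite[Theorem 1.2.2]{BEW} states that
$$
\mathcal G(a,b,q)=|q/a|^{1/2}\,e\Big(\frac{|aq|-b^2}{8aq}\Big)\,\mathcal G(-q,-b,a).
$$
The sum is unchanged under $(a,b)\mapsto(a-q,b+q)$ and under $b\mapsto b+2q$. Euclid's algorithm therefore evaluates $\gamma(0)=\mathcal G(-a,aq,q)/q$ in $O(\log(2q))$ steps.

\subsection{Rounding}\label{sec:round}
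All real numbers are kept to $\Lambda^3$ bits, and arithmetic and elementary functions then cost $\Ot(1)$. The functions that we evaluate have derivatives of size $\exp(O(\Lambda^{3/2}))$ in their parameters, and the FFT amplifies errors by a polynomial in its length. Rounding errors are therefore negligible.

Comparisons need only be approximate. The bounds on anchors hold with room to spare, and either branch of Lemma~\ref{lem:range} is valid near a threshold. A query that falls negligibly outside a table is moved to its boundary.

\end{document}
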